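# Consecutive quadratic residues below the Burgess threshold for almost all primes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Burgess proved that a run of consecutive quadratic residues or non-residues modulo $p$ has length $O(p^{1/4}\log p)$. Konyagin and Shparlinski asked whether, assuming the Generalised Riemann Hypothesis, the exponent can be lowered for almost all primes. We prove unconditionally that for almost all $p$, every such run has length at most $p^{1/6}(\log p)^2$. For almost all $p$ we also save a constant factor in character sums below the Burgess, Pólya–Vinogradov and Karatsuba thresholds. The main tool is a new cubic inequality for patterns of character values, which goes beyond Weil's bound on average over $p$.

## 1. Introduction

### 1.1. Known results

Let $\chi$ be a non-trivial character modulo a prime $p$. Three classical thresholds govern short character sums, and all three come from Weil's bound.

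* Sums of $\chi(a)$ over an arbitrary interval can be estimated once its length exceeds $p^{1/4+\varepsilon}$ (Burgess; see [B1] and [IK, Ch. 12]).
* Sums of $\chi(f(a))$, for a general polynomial $f$, can be estimated once the length exceeds $p^{1/2+\varepsilon}$ (the Pólya–Vinogradov method).
* Sums of $\alpha_a\beta_b\chi(a+b)$ over arbitrary sets $\mathcal A\times\mathcal B$ can be estimated once $|\mathcal A|>p^{1/2+\varepsilon}$ and $|\mathcal B|>p^\varepsilon$ (Karatsuba; see [FSX, Appendix A]).

Fouvry, Shparlinski and Xi [FSX] reach shorter ranges by summing over more variables. They recall that essentially nothing better than $p^{1/4+o(1)}$ is known for the distance between consecutive quadratic residues. As a substitute, they show that *some* product $mn$, taken from suitable dense sets, lies within $p^{1/5}$ of a quadratic residue. We address the gap problem itself.

For $p\equiv1\pmod d$, let $H_d(p)$ be the largest number of consecutive integers on which a character of order $d$ modulo $p$ is constant. Vinogradov conjectured that $H_2(p)=p^{o(1)}$. The best known bound is that of Burgess [B2], from 1963:
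$$H_d(p)\ll p^{1/4}\log p. \tag{1}$$

Konyagin and Shparlinski [KS, Problem 1] asked for an exponent below $1/4$ for runs of quadratic residues, for almost all primes and assuming GRH. They noted that even the bound $o(p^{1/4})$ was not known for any infinite sequence of primes.

Much more is known for an interval fixed independently of $p$ [KS, MSSX]. Zero-free half-planes for Dirichlet $L$-functions, such as the recent one in [O], control initial intervals. Neither kind of result controls the worst interval modulo $p$, and GRH itself is not known to do so.

### 1.2. New results

**Theorem 1.** *For each fixed $d\ge2$ and all $P\ge3$,*
$$\sum_{\substack{p\le P\\ p\equiv 1\ (d)}}H_d(p)^6\ll_d P^2(\log P)^{10}.$$
*In particular, all but $O_d(P/(\log P)^2)$ of these primes satisfy*
$$H_d(p)\le p^{1/6}(\log p)^2.$$

The case $d=2$ solves the problem of Konyagin and Shparlinski without GRH. For almost all $p$, *every* integer is within $p^{1/6+o(1)}$ of both a quadratic residue and a non-residue.

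The method passes all three thresholds above.

**Theorem 2.** *Fix $d\ge2$ and $0<\varepsilon<1/6$. There is $c=c(d,\varepsilon)>0$ such that each statement below holds for all but $O(P^{1-\varepsilon})$ primes $p\le P$ with $p\equiv1\pmod d$, and for every character $\chi$ of order $d$ modulo $p$.*

*(a) Every interval $I$ of at least $p^{1/6+\varepsilon}$ integers satisfies*
$$\Big|\sum_{a\in I}\chi(a)\Big|\le(1-c)|I|.$$

*(b) Let a non-constant $f\in\mathbb Z[X]$ without repeated roots be given in advance. Every interval $I$ of at least $p^{1/3+\varepsilon}$ integers satisfies*
$$\Big|\sum_{a\in I}\chi(f(a))\Big|\le(1-c)|I|.$$

*(c) Let a set $\mathcal B\subseteq[1,P]$ of at least $d\lceil\log(3P)/\log d\rceil$ integers be given in advance. For every $\mathcal A\subseteq\mathbb F_p$ with $|\mathcal A|\ge P^{1/3+\varepsilon}$ and all complex weights with $|\alpha_a|,|\beta_b|\le1$,*
$$\Big|\sum_{a\in\mathcal A}\sum_{b\in\mathcal B}\alpha_a\beta_b\chi(a+b)\Big|\le(1-c)|\mathcal A||\mathcal B|.$$

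*The implied constant depends only on $d$, $\varepsilon$ and, in (b), $f$.*

The interval, the set $\mathcal A$ and the weights may all depend on $p$. These theorems concern almost all primes and characters of fixed order. The saving in Theorem 2 is a constant factor, whereas the classical results save a power of $p$ in their longer ranges.

Both theorems follow from one inequality. Write $\|f\|$ for the sum of the absolute values of the coefficients of $f$, and $\mu_d$ for the group of $d$-th roots of unity.

Let $d\ge2$ and $e,n\ge1$ be integers. Let $f_1,\dots,f_n\in\mathbb Z[X]$ each have degree $de$ and satisfy $\|f_i\|\le Q$. Put
$$F=f_1\cdots f_n,\qquad \delta=\deg F,\qquad G=d^n.$$
Assume that $F$ has no repeated root and that $\delta\ge6$. Call a prime $p$ *admissible* if $p\equiv1\pmod d$, $3p\le G$, and $p$ divides neither the leading coefficient nor the discriminant of $F$. For $\sigma\in\mu_d(\mathbb F_p)^n$ put
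$$N_p(\sigma)=\#\{a\in\mathbb F_p:\ f_i(a)^{(p-1)/d}=\sigma_i\ \text{ for } 1\le i\le n\}.$$

**Theorem 3.** *With this notation,*
$$\sum_{p\ \mathrm{admissible}}\frac{\log p}{p^2}\sum_{\sigma:\ N_p(\sigma)\ge6\delta}N_p(\sigma)^3\ \le\ 36\,\delta^3\log\big(2^{de+2}d^2Q^n\big).$$

In our applications the right side is a power of $\log P$. Weil's bound then gives $\sum_\sigma N_p(\sigma)^2\le p^{1+o(1)}$ for $p\asymp P$, so no pattern occurs more than $p^{1/2+o(1)}$ times. Theorem 3 shows that, on average, the third moment is also at most $p^{1+o(1)}$. For almost all $p$, therefore, no pattern occurs more than $p^{1/3+o(1)}$ times.

### 1.3. The method

Let $Y$ be the curve $y_i^d=f_i(x)$, $1\le i\le n$. We expand sections of a line bundle on $Y\times Y$ to high order along the diagonal. In characteristic zero every expansion occurs, by a positivity theorem of Vojta.

A frequently occurring pattern modulo $p$ gives a twisted Frobenius graph that meets the diagonal too often for this to remain true modulo $p$. By thickening that graph both geometrically and $p$-adically, we show that the cokernel of the expansion map has large $p$-torsion. All primes contribute to the cokernel of a single integer matrix, whose torsion is bounded by Hadamard's inequality.

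The positivity statement is due to Vojta [V]; the form used here appears in [R, FM]. Intersecting the Frobenius graph with the diagonal goes back to Weil. Playing divisibility at many primes against archimedean size is familiar from transcendence theory and from Salberger's global version of the determinant method. The passage from intervals to patterns in Section 5 is Burgess's. The main new ingredient is the torsion estimate, Proposition 6.

## 2. Preliminaries

Sections 2–4 use the notation of Theorem 3. We may assume that an admissible prime exists. There are only finitely many.

### 2.1. The second moment

**Lemma 4.** *For admissible $p$, we have $\sum_\sigma N_p(\sigma)^2\le2\delta^2p$.*

*Proof.* Let $\chi$ have order $d$. Parseval's identity gives
$$\sum_\sigma N_p(\sigma)^2=\frac1G\sum_{s\in\{0,\dots,d-1\}^n}\Big|\sum_{a\in\mathbb F_p,\ F(a)\ne0}\chi\Big(\prod_i f_i(a)^{s_i}\Big)\Big|^2.$$
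For $s\ne0$, the polynomial $\prod f_i^{s_i}$ is not a constant times a $d$-th power modulo $p$. If it has $\nu$ distinct roots, Weil's bound [IK, Theorem 11.23] bounds its complete character sum by $(\nu-1)\sqrt p$. Omitting the other roots of $F$ changes the sum by at most $\delta-\nu$. The total is therefore at most $p^2/G+\delta^2p\le2\delta^2p$. ∎

### 2.2. The curve

Let
$$R=\mathbb Z[x,y_1,\dots,y_n]\big/\big(y_i^d-f_i(x):1\le i\le n\big).$$
This ring has the $\mathbb Z$-basis $x^jy^s$, where $j\ge0$ and $s\in\{0,\dots,d-1\}^n$. Glue $\operatorname{Spec}R$ to the chart with coordinates $x'=1/x$, $y_i'=y_i/x^e$ and equations $(y_i')^d=(x')^{de}f_i(1/x')$. We obtain a finite flat map $\pi:\mathcal Y\to\mathbb P^1_{\mathbb Z}$ of degree $G$.

Over $\mathbb Q$, and modulo each admissible prime, the $f_i$ have degree $de$ and simple, pairwise distinct roots. The Jacobian criterion shows that $\mathcal Y$ is smooth over $\mathbb Q$ and over $\mathbb Z_p$ for admissible $p$. The $f_i$ are independent modulo $d$-th powers, so the corresponding geometric fibres are connected by Kummer theory.

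The cover is ramified exactly over the roots of $F$, with index $d$. Its genus $g$ thus satisfies $2g-2=G(\delta(1-1/d)-2)$, and
$$g\ge2,\qquad 2g\le\delta G. \tag{2}$$

Let $M=\pi^*\mathcal O(1)$, which has degree $G$ on each fibre. Write $|s|=\sum s_i$. Since $\pi_*\mathcal O=\bigoplus_s\mathcal O(-e|s|)$, the standard trivialisation over $\operatorname{Spec}R$ identifies $H^0(\mathcal Y,M^a)$ with
$$V(a)=\operatorname{span}_{\mathbb Z}\{x^jy^s:\ j+e|s|\le a\}.$$

### 2.3. Positivity in characteristic zero

Let $Y=\mathcal Y_{\mathbb C}$. On $Y\times Y$, put $\Phi_1=\{\mathrm{pt}\}\times Y$ and $\Phi_2=Y\times\{\mathrm{pt}\}$, and let $\Delta$ be the diagonal.

**Lemma 5** (Vojta; see [R, FM]). *The class $2g\Phi_1+2\Phi_2-\Delta$ is nef.*

*Proof.* Let $C$ be an integral curve. Put $a=C\cdot\Phi_1$, $b=C\cdot\Phi_2$ and $c=C\cdot\Delta$. We must show that $c\le2ga+2b$. This is clear if $C$ is a fibre, so assume $a,b\ge1$.

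Apply adjunction to $C$, and Riemann–Hurwitz to the second projection from its normalisation. This gives
$$C^2+(2g-2)(a+b)\ge(2g-2)b,$$
so $C^2\ge-(2g-2)a$.

The classes $C-b\Phi_1-a\Phi_2$ and $\Delta-\Phi_1-\Phi_2$ are orthogonal to $\Phi_1$ and $\Phi_2$. Their squares are $C^2-2ab$ and $-2g$, and their product is $c-a-b$. By the Hodge index theorem,
$$(c-a-b)^2\le2g(2ab-C^2)\le4ga(b+g-1)\le(ga+b+g-1)^2.$$
Hence $c\le(g+1)a+2b+g-1\le2ga+2b$. ∎

### 2.4. Restriction to a thickened diagonal

Let $K$ be a large multiple of $G$. We will let $K\to\infty$ with all other data fixed. On $\mathcal Y\times\mathcal Y$ put
$$L=M^{2\delta K}\boxtimes M^{3K/G},\qquad V=V(2\delta K)\otimes_{\mathbb Z}V(3K/G).$$
Elements of $V$ are sections of $L$. By the Künneth formula, they span all its sections over $\mathbb Q$.

Fix an admissible $p$. Let $X=(\mathcal Y\times\mathcal Y)_{\mathbb Z_p}$, and let $J$ be the ideal sheaf of its diagonal. Define
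$$T_p=H^0(X,L/J^KL),\qquad C_p=\operatorname{coker}(V\otimes\mathbb Z_p\to T_p).$$

The sheaf $L/J^KL$ is filtered with graded pieces
$$\mathcal L_k=J^kL/J^{k+1}L=L|_\Delta\otimes\Omega^{\otimes k},\qquad 0\le k<K,$$
where $\Omega$ is the sheaf of relative differentials of $\mathcal Y_{\mathbb Z_p}$. These are line bundles on $\mathcal Y_{\mathbb Z_p}$, of fibre degree
$$\deg\mathcal L_k=K(2\delta G+3)+k(2g-2)>2g-2. \tag{3}$$
Their first cohomology vanishes. Hence $T_p$ is filtered with graded pieces $H^0(\mathcal L_k)$, and is a free $\mathbb Z_p$-module. By Riemann–Roch and (2), its rank $\rho$ is independent of $p$ and satisfies
$$\rho\le K^2(2\delta G+3+g)\le3\delta GK^2. \tag{4}$$

In characteristic zero, $L(-K\Delta)$ is the $(K/G)$-th power of a fixed line bundle with numerical class
$$G\big[(2g\Phi_1+2\Phi_2-\Delta)+(2\delta G-2g)\Phi_1+\Phi_2\big].$$
By Lemma 5 and (2), this is a nef class plus an ample class, so it is ample. Serre vanishing gives $H^1(Y\times Y,L(-K\Delta))=0$ for large $K$. Thus $V\otimes\mathbb Q_p\to T_p\otimes\mathbb Q_p$ is surjective, and **$C_p$ is finite** for large $K$.

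## 3. Repeated patterns force torsion

**Proposition 6.** *For each admissible $p$, as $K\to\infty$ through multiples of $G$,*
$$\operatorname{length}_{\mathbb Z_p}C_p\ \ge\ \frac{GK^3}{12\delta^2p^2}\sum_{\sigma:\ N_p(\sigma)\ge6\delta}N_p(\sigma)^3-O(K^2).$$
*The implied constant may depend on everything except $K$.*

*Proof.* Extend scalars to the ring $W$ of Witt vectors of $\overline{\mathbb F}_p$. This extension is flat and unramified, so it commutes with cohomology and preserves lengths.

Throughout the proof, $\sigma$ ranges over the patterns with $N_\sigma:=N_p(\sigma)\ge6\delta$. Put
$$m_\sigma=\Big\lfloor\frac{KN_\sigma}{\delta p}\Big\rfloor.$$
Take $K$ large enough that $K\ge g$ and every $m_\sigma\ge1$. We construct a large finite quotient $E$ of $T_p\otimes W$ in which the image of $V\otimes W$ is small.

**Step 1: Frobenius graphs.** On the special fibre $\overline Y=\mathcal Y_{\overline{\mathbb F}_p}$, consider the morphism
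$$\varphi_\sigma(x,y_1,\dots,y_n)=(x^p,\sigma_1^{-1}y_1^p,\dots,\sigma_n^{-1}y_n^p).$$
It is Frobenius followed by an automorphism, so it has degree $p$. Let $\Gamma_\sigma$ be its graph, viewed as a curve in the special fibre of the regular threefold $X_W$. Let $I_\sigma\subset\mathcal O_{X_W}$ be its ideal, which contains $p$.

If $a$ is counted by $N_\sigma$, then $\overline Y$ has $G$ points above $a$. At each of them $y_i^{p-1}=f_i(a)^{(p-1)/d}=\sigma_i$, so each is fixed by $\varphi_\sigma$. We obtain a set $\Xi_\sigma\subset\Gamma_\sigma\cap\Delta$ of $GN_\sigma$ points. The sets $\Xi_\sigma$ are pairwise disjoint, because $a$ determines $\sigma$.

**Step 2: the module $E$.** Let $\xi\in\Xi_\sigma$ lie above $a$, and lift $a$ to an integer. Write $x$ and $t$ for the $x$-coordinates on the two factors. Since $\pi$ is étale above $a$, the elements $p,\ x-a,\ t-a$ are regular parameters at $\xi$.

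Put $z=t-x$ and $w=t-x^p$. Then
$$z=(t-a)-(x-a),\qquad w\equiv(t-a)-(x-a)^p\pmod p.$$
Thus $p,z,w$ are also regular parameters, and locally $J=(z)$ and $I_\sigma=(p,w)$. It follows that
$$E_\xi=L_\xi\big/(J^K+I_\sigma^{m_\sigma})L_\xi$$
has length $K\binom{m_\sigma+1}{2}$. Setting $E=\bigoplus_\sigma\bigoplus_{\xi\in\Xi_\sigma}E_\xi$, we get
$$\operatorname{length}E=\sum_\sigma\binom{m_\sigma+1}{2}KGN_\sigma. \tag{5}$$

**Step 3: the map $T_p\otimes W\to E$ is surjective.** Filter both sides by powers of $J$. It suffices to prove that
$$H^0(\mathcal Y_W,\mathcal L_k)\longrightarrow J^kE/J^{k+1}E$$
is surjective for each $k<K$.

By smoothness, each $\xi$ lifts to a section $\widetilde\xi\in\mathcal Y(W)$. Define the relative effective divisor
$$D=\sum_\sigma\sum_{\xi\in\Xi_\sigma}m_\sigma\widetilde\xi.$$
On the diagonal, $I_\sigma$ restricts near $\xi$ to the maximal ideal of $\xi$, which contains the ideal of $\widetilde\xi$. Therefore $J^kE/J^{k+1}E$ is a quotient of $H^0(D,\mathcal L_k|_D)$.

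Lemma 4 gives
$$\deg D=G\sum_\sigma m_\sigma N_\sigma\le\frac{GK}{\delta p}\sum_\sigma N_\sigma^2\le2\delta GK.$$
By (3), $\mathcal L_k(-D)$ has fibre degree at least $3K>2g-2$, so its first cohomology vanishes. Hence $H^0(\mathcal Y_W,\mathcal L_k)\to H^0(D,\mathcal L_k|_D)$ is surjective, as required.

**Step 4: the image of $V\otimes W$.** The map $V\otimes W\to E$ factors through
$$\bigoplus_\sigma H^0(X_W,L/I_\sigma^{m_\sigma}L).$$
Fix $\sigma$ and omit it from the notation.

The conormal bundle of $\Gamma$ in the special fibre is $\varphi^*\Omega$, of degree $p(2g-2)$. There is an exact sequence
$$0\to\mathcal O_\Gamma\to I/I^2\to\varphi^*\Omega\to0,$$
whose first term is generated by $p$. Since $\Gamma$ is regularly embedded, $I^j/I^{j+1}=\operatorname{Sym}^j(I/I^2)$. Thus $L/I^mL$ has a filtration with one graded piece $L|_\Gamma\otimes(\varphi^*\Omega)^{\otimes i}$ for each pair $(i,j)$ with $0\le i\le j<m$.

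We have $\deg L|_\Gamma=K(2\delta G+3p)$. On $\Gamma$, a line bundle of degree $b\ge0$ has at most $b+1$ independent sections. Summing over $(i,j)$ gives
$$\operatorname{length}H^0(X_W,L/I^mL)\le\binom{m+1}{2}\Big(K(2\delta G+3p)+1+\frac{(m-1)p(2g-2)}3\Big).$$
Since $3p\le G$ and $N\ge6\delta$,
$$K(2\delta G+3p)\le KG(2\delta+1)\le\frac{KGN}2.$$
By (2) and the choice of $m$,
$$1+\frac{(m-1)p(2g-2)}3\le\frac{mp(2g-2)}3\le\frac{KGN}3.$$
Comparing with (5), the image of $V\otimes W$ has length at most $\frac56\operatorname{length}E$.

**Conclusion.** By Step 3, $C_p\otimes W$ surjects onto the quotient of $E$ by this image. Therefore
$$\operatorname{length}C_p\ge\frac{KG}6\sum_\sigma\binom{m_\sigma+1}{2}N_\sigma.$$
Substituting $m_\sigma=KN_\sigma/(\delta p)+O(1)$ proves the proposition. ∎

## 4. Bounding the total torsion

**Proposition 7.** *As $K\to\infty$ through multiples of $G$,*
$$\sum_{p\ \mathrm{admissible}}\log|C_p|\le3\delta GK^3\log\big(2^{de+2}d^2Q^n\big)+O(K^2\log K).$$

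*Proof.* **Step 1: an integral Taylor expansion.** Write $(x,y_i)$ and $(t,u_i)$ for the coordinates on the two factors of $R\otimes R$. Introduce a variable $\zeta$, and put
$$h_i=\frac{f_i(x+d^2F(x)\zeta)-f_i(x)}{d^2f_i(x)}
=\frac{F}{f_i}\,\zeta\sum_{k\ge1}\frac{f_i^{(k)}(x)}{k!}(d^2F\zeta)^{k-1}. \tag{6}$$
Then $h_i\in\zeta\,\mathbb Z[x,\zeta]$.

The numbers $d^{2k}\binom{1/d}{k}$ are integers. Indeed, at a prime not dividing $d$, the binomial coefficient is already integral. At a prime dividing $d$, we use that its denominator divides $d^kk!$ and that $k!$ has valuation at most $k$. Hence the binomial series $(1+d^2h_i)^{1/d}$ lies in $\mathbb Z[x][[\zeta]]$.

We can therefore define a ring homomorphism
$$\Theta:R\otimes R\to\Lambda:=R[\zeta]/(\zeta^K)$$
by taking the identity on the first factor and setting
$$t\mapsto x+d^2F\zeta,\qquad u_i\mapsto y_i(1+d^2h_i)^{1/d}.$$
It respects the relations $u_i^d=f_i(t)$ by (6). The group $\Lambda$ is free abelian, with basis $x^jy^s\zeta^k$.

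**Step 2: every $C_p$ embeds in the torsion of $\Lambda/\Theta(V)$.** Let $p$ be admissible. The ring $R_p=R\otimes\mathbb Z_p$ is a domain. Modulo $\zeta$, the map $\Theta$ is multiplication, so it sends $J$ into $(\zeta)$. Restriction to the affine chart, followed by $\Theta$, gives
$$T_p\longrightarrow(R_p\otimes_{\mathbb Z_p}R_p)/J^K\longrightarrow\Lambda\otimes\mathbb Z_p.$$

Both maps are injective, as we check on graded pieces. The first restricts sections of a line bundle on an integral scheme to a dense open set. The second induces an $R_p$-linear map $J^k/J^{k+1}\to R_p\zeta^k$, which sends $(t-x)^k$ to $(d^2F)^k\zeta^k\ne0$. Its source is an invertible module over the domain $R_p$, so this non-zero map is injective.

It follows that $C_p$ embeds in $(\Lambda/\Theta(V))\otimes\mathbb Z_p$. Since $C_p$ is finite, $\Theta(V)$ has rank $\rho$, and $C_p$ embeds in the $p$-primary torsion of $\Lambda/\Theta(V)$.

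By the Smith normal form, the torsion subgroup of $\Lambda/\Theta(V)$ has order equal to the greatest common divisor of the $\rho\times\rho$ minors of $\Theta|_V$. Hence
$$\prod_{p\ \mathrm{admissible}}|C_p|\quad\text{divides a non-zero }\rho\times\rho\text{ minor of }\Theta|_V. \tag{7}$$

**Step 3: the size of the entries.** Put $r=(2^{de+1}d^2Q^n)^{-1}$, and use the submultiplicative norm
$$\Big\|\sum c_{jk}x^j\zeta^k\Big\|_r=\sum|c_{jk}|r^k.$$
We have $\|d^2F\zeta\|_r\le1$ and $\sum_k\|f_i^{(k)}/k!\|\le2^{de}Q$. Thus (6) gives $\|d^2h_i\|_r\le1/2$. For $0\le\theta\le1$ we have $|\binom\theta k|\le1$, and so $\|(1+d^2h_i)^\theta\|_r\le2$.

A basis element $x^jy^st^lu^{s'}$ of $V$ has $l\le3K/G\le K$. Its image is
$$x^jy^{s+s'}(x+d^2F\zeta)^l\prod_i(1+d^2h_i)^{s_i'/d}.$$
Reducing $y^{s+s'}$ to a basis monomial introduces a product of distinct $f_i$, of norm at most $Q^n$. Every matrix entry therefore has absolute value at most $(2Q)^n(2/r)^K$.

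By (7) and Hadamard's inequality,
$$\sum_p\log|C_p|\le\rho\log\big(\sqrt\rho\,(2Q)^n(2/r)^K\big).$$
The proposition follows from (4). ∎

**Proof of Theorem 3.** We have $\log|C_p|=(\log p)\operatorname{length}C_p$. Sum Proposition 6 over the finitely many admissible primes and compare with Proposition 7. Divide by $GK^3/(12\delta^2)$ and let $K\to\infty$. ∎

## 5. Patterns and runs

From now on $d$ is fixed, $P$ is large, and
$$n=\Big\lceil\frac{\log 3P}{\log d}\Big\rceil,\qquad\ell=dn\asymp\log P.$$
All primes considered satisfy $p\le P$ and $p\equiv1\pmod d$.

Fix $e,\kappa\ge1$. A *test family* is a list $q_1,\dots,q_\ell\in\mathbb Z[X]$ of polynomials of degree $e$, with $\|q_j\|\le P^\kappa$, whose product has no repeated root. Call $p$ *good* if it divides neither the leading coefficient nor the discriminant of this product. These two integers have logarithmic size $O((\log P)^3)$, so all but $O((\log P)^3)$ primes are good.

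For $\chi$ of order $d$ and $\tau\in\mu_d(\mathbb C)^\ell$, put
$$N_\chi(\tau)=\#\{a\in\mathbb F_p:\chi(q_j(a))=\tau_j\text{ for all }j\},\qquad S(p)=\sum_\tau N_\chi(\tau)^3.$$
The number $S(p)$ does not depend on the choice of $\chi$.

**Corollary 8.** *Uniformly over test families,*
$$\sum_{p\ \mathrm{good}}S(p)\ll_{d,e,\kappa}P^2(\log P)^4.$$

This is sharp up to logarithms, since $S(p)\ge p-e\ell$.

*Proof.* Divide the $q_j$ into $n$ blocks of size $d$, and let $f_i$ be the product of the $i$-th block. Theorem 3 applies with $\delta=e\ell$ and $Q=P^{d\kappa}$, and every good prime is admissible. The pattern of the $q_j$ determines that of the $f_i$, so $S(p)\le\sum_\sigma N_p(\sigma)^3$.

The right side of Theorem 3 is $O((\log P)^5)$, and $p^2/\log p\le P^2/\log P$. Thus the terms with $N_p(\sigma)\ge6\delta$ contribute $O(P^2(\log P)^4)$. By Lemma 4, the remaining terms contribute at most $12\delta^3p$ for each $p$, which is $O(P^2(\log P)^3)$ in total. ∎

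The next lemma is the standard counting step in Burgess's method.

**Lemma 9.** *Let $x,U,Z$ be integers with $1\le U\le Z$ and $2UZ\le p$. As $(m,u)$ runs over any set containing at least half of the integer pairs in $[1,Z]\times[1,U]$, the residue $(x+m)/u$ takes $\gg UZ/\log(2U)$ distinct values modulo $p$.*

*Proof.* Count the solutions of $u_2(x+m_1)\equiv u_1(x+m_2)\pmod p$ in the full box. Fix $u_1\le u_2$. The difference $(v_1,v_2)$ of two solutions satisfies $u_2v_1\equiv u_1v_2\pmod p$, and this is an equality because $2UZ\le p$. So there are at most $1+Z\gcd(u_1,u_2)/u_2$ solutions.

The sum $\sum_{u_1\le u_2}\gcd(u_1,u_2)/u_2$ is at most the number of divisors of $u_2$. The total count is therefore $O(UZ\log(2U))$, and Cauchy–Schwarz finishes the proof. ∎

**Proof of Theorem 1.** Use the test family $q_j=X+j$, for which every $p>\ell$ is good. Primes with $H_d(p)<4\ell$ contribute $O(P(\log P)^6)$.

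Suppose that $H=H_d(p)\ge4\ell$, and that $\chi$ is constant on $x+1,\dots,x+H$. The constant is non-zero, and $p>H>\ell$. Set
$$Z=\lfloor H/2\rfloor,\qquad U=\lfloor Z/\ell\rfloor. \tag{8}$$
By (1), $2UZ\le H^2/(2\ell)\le p$ when $P$ is large.

Let $a=(x+m)/u$, where $1\le m\le Z$ and $1\le u\le U$. For $1\le j\le\ell$ we have
$$\chi(a+j)=\overline{\chi(u)}\,\chi(x+m+uj),\qquad 1\le m+uj\le H. \tag{9}$$
Thus $a$ has one of the $d$ constant patterns. By Lemma 9, one of these patterns occurs $\gg H^2/(\log P)^2$ times. Hence
$$H^6\ll S(p)(\log P)^6.$$
Corollary 8 gives the sixth moment bound.

It follows that $O(P/(\log P)^2)$ primes in $(P/2,P]$ have $H_d(p)>p^{1/6}(\log p)^2$. Dyadic summation gives the second assertion. ∎

## 6. Proof of Theorem 2

Given a test family, let $\mathcal X_\gamma(\chi,\tau)$ be the set of $a\in\mathbb F_p$ with the following property: for some $\omega\in\mu_d$, we have $\chi(q_j(a))=\omega\tau_j$ for all but at most $\gamma\ell$ indices $j$.

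Call $p$ *exceptional* for the family if it is not good, or if $S(p)>P^{1+\varepsilon}(\log P)^4$. By Corollary 8, there are $O(P^{1-\varepsilon})$ exceptional primes, uniformly in the family.

**Lemma 10.** *There is $\gamma=\gamma(d,\varepsilon)>0$ such that, for every non-exceptional $p$ and all $\chi,\tau$,*
$$|\mathcal X_\gamma(\chi,\tau)|\ll P^{1/3+3\varepsilon/4}.$$

*Proof.* At most $e\ell$ elements $a$ are roots of some $q_j$. The other elements of $\mathcal X_\gamma(\chi,\tau)$ have their patterns in a set of size at most
$$d\sum_{i\le\gamma\ell}\binom\ell i d^i\le d(3d/\gamma)^{\gamma\ell}.$$
This is $O(P^{\varepsilon/2})$ if $\gamma$ is small enough. Hölder's inequality gives
$$|\mathcal X_\gamma(\chi,\tau)|\ll\ell+P^{\varepsilon/3}S(p)^{1/3}\ll P^{1/3+3\varepsilon/4}.\qquad∎$$

We also use the following fact.

> $(*)$ If $z_1,\dots,z_H\in\mu_d\cup\{0\}$ and $|\sum z_i|>(1-c)H$ with $c$ small, then all but $O_d(cH)$ of the $z_i$ equal a single $\omega\in\mu_d$.

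To see this, note that $\sum_{i,j}(1-\operatorname{Re}z_i\overline{z_j})\le2cH^2$. Every term is non-negative, and is $\gg_d1$ unless $z_i=z_j\ne0$. Now choose $j$ to minimise the sum over $i$.

Below, $c$ is sufficiently small in terms of $d$ and $\gamma$, and $\mathbf 1=(1,\dots,1)$. For (a) and (b), dyadic summation lets us assume $P/2<p\le P$.

**(a)** Let $p$ be non-exceptional for $q_j=X+j$. By subdividing $I$, it suffices to treat $I=\{x+1,\dots,x+H\}$ with $H_0\le H<2H_0$, where $H_0=\lceil p^{1/6+\varepsilon}\rceil$.

Suppose the asserted bound fails. By $(*)$, $\chi$ equals some $\omega\in\mu_d$ at all but $O(cH)$ points of $I$. Define $Z$ and $U$ by (8), so that $2UZ\le p$. For each $u$ and $j$, only $O(cH)$ values $m\le Z$ have $\chi(x+m+uj)\ne\omega$. Hence, for at least half of the pairs $(m,u)$, this happens for at most $\gamma\ell$ indices $j$.

By (9) and Lemma 9,
$$|\mathcal X_\gamma(\chi,\mathbf 1)|\gg\frac{H^2}{(\log P)^2}\gg\frac{P^{1/3+2\varepsilon}}{(\log P)^2}.$$
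This contradicts Lemma 10.

**(b)** Choose a positive integer $h$ larger than every distance between two complex roots of $f$. Then $q_j=f(X+hj)$ is a test family for large $P$. Let $p$ be non-exceptional for it. We may assume $H_0\le|I|<2H_0<p$, where now $H_0=\lceil p^{1/3+\varepsilon}\rceil$.

If the bound fails, $(*)$ gives an $\omega\in\mu_d$ such that, for each $j$, we have $\chi(q_j(a))=\omega$ for all but $O(c|I|)+h\ell$ elements $a\in I$. At least half of $I$ therefore lies in $\mathcal X_\gamma(\chi,\mathbf 1)$. This contradicts Lemma 10.

**(c)** Suppose the bound fails at $p$. After rotating the weights, the numbers $z(a,b)=\alpha_a\beta_b\chi(a+b)$ have real mean greater than $1-c$. The mean of $|1-z(a,b)|^2$ is then at most $2c$. So $|1-z(a,b)|<1/(10d)$ for all but a proportion $200d^2c$ of the pairs.

If this inequality holds at all four pairs $(a,b)$, $(a,b')$, $(a',b)$, $(a',b')$, then
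$$\chi(a+b)\chi(a'+b')\overline{\chi(a+b')}\,\overline{\chi(a'+b)}=1.$$
Indeed, the left side is a $d$-th root of unity. It has the same argument as $z(a,b)z(a',b')\overline{z(a,b')}\,\overline{z(a',b)}$, and this argument is less than $2\pi/d$ in absolute value.

Fix $(a',b')$ by averaging. We obtain $\omega_a,\tau_b\in\mu_d$ such that
$$\chi(a+b)=\omega_a\tau_b \tag{10}$$
for all but a proportion $800d^2c$ of $\mathcal A\times\mathcal B$.

For at least half of the $\ell$-element subsets $\mathcal B'\subseteq\mathcal B$, equation (10) fails on at most a proportion $1600d^2c$ of $\mathcal A\times\mathcal B'$. Take $c\le\gamma/(3200d^2)$. For each such $\mathcal B'$, at least half of $\mathcal A$ lies in the set $\mathcal X_\gamma(\chi,(\tau_b)_{b\in\mathcal B'})$ belonging to the test family $(X+b)_{b\in\mathcal B'}$. Since $|\mathcal A|\ge P^{1/3+\varepsilon}$, Lemma 10 shows that $p$ is exceptional for that family.

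Thus every prime at which (c) fails is exceptional for at least half of these families. Each family has $O(P^{1-\varepsilon})$ exceptional primes, so double counting proves (c). ∎
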